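\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Mart}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\Points}{{::}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\title{Logarithmic Fluctuations for Internal Aggregation Models with Multiple Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Levine and Peres showed that internal DLA, the rotor-router model and the divisible sandpile on $\delta\Z^d$ have a common scaling limit, given by an obstacle problem. We prove a quantitative form of their theorem which needs no regularity of the initial density or of the free boundary. The internal DLA cluster lies between the limit shapes obtained by eroding and dilating the initial density by a distance of order $\delta\log(1/\delta)$ in the plane, and $\delta\sqrt{\log(1/\delta)}$ in higher dimensions. Both orders are optimal. We obtain logarithmic bounds for the other two models as well. We also show that the fluctuations of planar internal DLA from a single source are of exact order $\log r$, and that the same is true of rotor-router aggregation for suitable initial rotors.
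\end{abstract}

\tableofcontents

\section{Introduction}

Place a particle at each point of a finite set $A\subset\Z^d$, and another at each point of a finite set $B$. Wherever two particles share a site, let one of them perform simple random walk until it finds an empty site. The resulting random set is the \emph{smash sum} of Diaconis and Fulton \cite{DF}. Levine and Peres \cite{LP10} proved that it has a deterministic scaling limit. In this paper we find the size of the error, for arbitrary $A$ and $B$.

The same process, started from any finite configuration of particles, is called \emph{internal DLA}. It has two deterministic relatives. In the \emph{rotor-router model}, each site sends successive particles to its $2d$ neighbors in a fixed cyclic order. In the \emph{divisible sandpile}, each site keeps one unit of mass and shares the excess equally among its neighbors. In all three models the result (for internal DLA, its law) does not depend on the order of the moves, and the set of fully occupied sites increases with the initial configuration.

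To describe the limit, normalize the Laplacian on $\R^d$, $d\ge2$, so that $\Delta|x|^2=1$. Given a bounded measurable density $\sigma\ge0$ with compact support, let $u[\sigma]$ be the smallest nonnegative continuous function satisfying $\sigma+\Delta u\le1$ in the sense of distributions. This is the \emph{odometer function} of \cite{LP10}, defined there as the gap between an obstacle and its least superharmonic majorant. The occupied set is
\[ D(\sigma)=\{u[\sigma]>0\}\cup\{\sigma>0\}, \]
and the smash sum of two sets in $\R^d$ is $A\oplus B=D(1_A+1_B)$. The main result of \cite{LP10} concerns integer-valued densities $\sigma$ which are continuous almost everywhere, and for which $\{\sigma\ge1\}$ is the closure of an open set. It says that the three models on $\delta\Z^d$ converge to this shape as $\delta\to0$. It gives no rate.

Much more is known for a single point source, where the limit is a ball \cite{LBG,LP09}. For a cluster of radius $r$ in $\Z^d$, the fluctuations of internal DLA are $O(\log r)$ if $d=2$ and $O(\sqrt{\log r})$ if $d\ge3$, by work of Jerison, Levine and Sheffield \cite{JLS1,JLS2} and of Asselah and Gaudilli\`ere \cite{AG1,AG2}. The rotor-router fluctuations are $O(\log r)$ \cite{LP17}. For extended sources, the best rate we know of is due to Darrow \cite{Darrow}. He bounds the error for planar internal DLA by $\delta^{3/5}$, assuming that the sources lie strictly inside a filled domain and that the limit shape stays smooth while the mass is added.

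In general $D(\sigma)$ can have cusps, and holes which are about to close, and near such places a small change in $\sigma$ can move the boundary a long way. We therefore measure the error in the initial density. Define the \emph{dilation} and the \emph{erosion} of $\sigma$ by
\[ \sigma^\eps(x)=\sup_{|y-x|<\eps}\sigma(y),\qquad \sigma_\eps(x)=\inf_{|y-x|<\eps}\sigma(y). \]
These are semicontinuous for every $\sigma$. For $\sigma=1_A$ they are the indicators of the outer and inner neighborhoods $A^\eps$ and $A_\eps$. Write $A^\Points=A\cap\delta\Z^d$, and set
\[ \alpha=1\quad\text{if }d=2,\qquad\alpha=2\quad\text{if }d\ge3. \]
For the rotor-router model we also need a small correction on the set where $\sigma=1$, namely
\begin{equation}\label{theta}
\theta(x)=\min\Big\{\frac14,\ \frac{\kappa\delta}{\dist(x,\{\sigma\ne1\})}\Big\}1_{\{\sigma(x)=1\}}.
\end{equation}
It vanishes if $\sigma$ omits the value $1$. Our main result is the following.

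\begin{theorem}\label{main}
For all $d\ge2$ and $M\ge1$ there are positive constants $C,c,\kappa$ with the following property. Let $\sigma:\R^d\to\{0,1,\dots,M\}$ be any function supported in the unit ball. Let $\delta\le\frac12$ and $\eps\le1$, and let $\mu:\delta\Z^d\to\Z$ satisfy $\sigma_{d\delta}\le\mu\le\sigma^{d\delta}$. Let $\mathcal D,\mathcal I,\mathcal R$ be the clusters formed from $\mu$ by the divisible sandpile, internal DLA and the rotor-router model.
\begin{enumerate}
\item[(i)] If $\eps\ge C\delta\sqrt{\log(1/\delta)}$, then $D(\sigma_\eps)^\Points\subset\mathcal D\subset D(\sigma^\eps)$.
\item[(ii)] If $\eps\ge C\delta(\log(1/\delta))^{1/\alpha}$, then with probability at least $1-e^{-c(\eps/\delta)^\alpha}$,
\[ D(\sigma_\eps)^\Points\subset\mathcal I\subset D(\sigma^\eps). \]
\item[(iii)] If $\eps\ge C\delta\log(1/\delta)$, then for all initial rotors,
\[ D\big((\sigma-\theta)_\eps\big)^\Points\subset\mathcal R\subset D\big((\sigma+\theta)^\eps\big). \]
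\end{enumerate}
\end{theorem}

The condition on $\mu$ allows both the restriction of $\sigma$ to the lattice and the rounded box averages of \cite{LP10}. The main theorem of \cite{LP10} follows, with its hypothesis $\delta_n\log n\to0$ weakened to $\delta_n^2\log n\to0$ when $d\ge3$; see section~\ref{s.regular}. Taking $\sigma=1_A+1_B$ in (ii), we find that for \emph{any} subsets $A,B$ of the unit ball, the Diaconis--Fulton sum $\mathcal I$ of $A^\Points$ and $B^\Points$ satisfies
\[ (A_\eps\oplus B_\eps)^\Points\subset\mathcal I\subset A^\eps\oplus B^\eps \]
with the stated probability.

In the next two theorems, $\eps_\delta$ denotes $\delta\sqrt{\log(1/\delta)}$ for the divisible sandpile, $\delta(\log(1/\delta))^{1/\alpha}$ for internal DLA, and $\delta\log(1/\delta)$ for the rotor-router model. The conclusions hold for all small $\delta$, and for internal DLA with probability tending to one. The constants may depend on the sources.

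\begin{theorem}\label{points}
Fix $x_1,\dots,x_k\in\R^d$ and $\lambda_1,\dots,\lambda_k>0$. Let $Q(t)$ be the smash sum of the balls of volume $t\lambda_i$ centered at $x_i$. For each $i$, start $\lfloor\lambda_i\delta^{-d}\rfloor$ particles at the point of $\delta\Z^d$ nearest $x_i$. In each of the three models, the cluster $\mathcal A$ satisfies
\[ Q(1-C\eps_\delta)^\Points\subset\mathcal A\subset Q(1+C\eps_\delta). \]
\end{theorem}

Here the balls may be tangent, and $Q(1)$ may be singular. Where the boundary is regular, our bounds become bounds on distance. Call $x_0\in\partial D(\sigma)$ \emph{regular} if it lies outside the closed support of $\sigma$, and $D(\sigma)^c$ has positive upper Lebesgue density at $x_0$. Write $\Leb$ for Lebesgue measure.

\begin{theorem}\label{regular}
In the setting of Theorem~\ref{main}, suppose that $\Leb\{\sigma^r\ne\sigma_r\}=O(r)$ as $r\to0$. Let $D=D(\sigma)$, and let $\mathcal A$ be any of the three clusters.
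\begin{enumerate}
\item[(i)] The symmetric difference of $\mathcal A$ and $D^\Points$ has at most $C\eps_\delta\delta^{-d}$ points.
\item[(ii)] Every regular point is the center of a ball $B$, independent of $\delta$, such that
\[ (D_{C\eps_\delta})^\Points\cap B\subset\mathcal A\cap B\subset D^{C\eps_\delta}. \]
For the divisible sandpile, $\eps_\delta$ can be replaced here by $\delta$.
\end{enumerate}
\end{theorem}

Thus near a regular point each model obeys the bound known for a single source. In the plane, this improves the rate $\delta^{3/5}$ to $\delta\log(1/\delta)$ at a fixed time, with no assumption about the shape at earlier times.

Our last result shows that these orders cannot be improved for internal DLA, nor for the planar rotor-router model. For $A\subset\Z^2$, let $\err_R(A)$ be the infimum of those $m\ge0$ for which $B(o,R-m)\cap\Z^2\subset A\subset B(o,R+m)$.

\begin{theorem}\label{lower}
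There is a constant $c>0$ for which the following holds. In \emph{(i)} and \emph{(ii)}, start either $\lfloor\pi R^2\rfloor$ particles at the origin $o\in\Z^2$, or two particles at each site of $B(o,R/\sqrt2)$.
\begin{enumerate}
\item[(i)] For internal DLA, $\PP(\err_R(\mathcal I)\ge c\log R)\to1$ as $R\to\infty$.
\item[(ii)] For all large $R$ there are initial positions of the clockwise rotors for which $\err_R(\mathcal R)\ge c\log R$.
\item[(iii)] If $d\ge3$ and $\eps=c(d)\,\delta\sqrt{\log(1/\delta)}$, then there are densities $\sigma:\R^d\to\{0,2\}$, depending on $\delta$, for which $\PP(\mathcal I\subset D(\sigma^\eps))\to0$.
\end{enumerate}
\end{theorem}

For a point source, part (i) confirms the expectation of \cite{JLS1} that $\log R$ is the true order. This question is recorded as open in \cite{BSY}. The earlier lower bound, due to Asselah and Gaudilli\`ere \cite{AG3}, is of order $\sqrt{\log R\log\log R}$ along a subsequence, and part (iii) is a simple variant of their tentacle construction. It is asked in \cite{LP17} whether the rotor-router fluctuations are bounded. Part (ii) shows that they are not, if the initial rotors are arbitrary. We do not know whether the factor $\sqrt{\log(1/\delta)}$ is needed in Theorem~\ref{main}(i).

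The proof of Theorem~\ref{main} compares odometer functions. As in \cite{JLS1} for internal DLA and \cite{HP} for rotors, we control the error by summing a test function over the particles. Our test function is the Green's function of a random walk which is killed slowly outside the divisible sandpile cluster. Comparison with a dilation is a standard device in free boundary problems \cite{Caf87}. Its use here is that dilating $\sigma$ by $h$ raises the odometer by roughly $h$ times its gradient, or more. The main new step, Proposition~\ref{key}, turns this gain into bounds on the Green's function. These bounds take the place of Poisson kernel estimates in a ball, and they hold whatever the shape of the cluster.

\section{Potential Theory Background}\label{s.background}

Except in section~\ref{s.regular}, we rescale space so that the lattice is $\Z^d$. Then $\sigma$ is supported in the ball of radius $R=1/\delta$, and we may assume that $R$ is large. The letters $C,c$ denote positive constants depending only on $d$ and $M$. We write $B(x,r)$ for an open ball or for the set of its lattice points, and functions on $\Z^d$ are dilated and eroded using these lattice balls. Sums with no range are over $\Z^d$. On the lattice,
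\[ \Delta g(x)=\frac1{2d}\sum_{y\sim x}\big(g(y)-g(x)\big),\qquad|\nabla g|(x)=\max_{y\sim x}|g(y)-g(x)|. \]

\subsection{Odometers}

Let $\tau:\Z^d\to[0,M+1]$ be supported in $B(o,CR)$. We use the following facts from \cite[section 3]{LP10}. The divisible sandpile odometer $U[\tau]$ is the least nonnegative function for which the final density $\nu=\tau+\Delta U[\tau]$ is at most $1$. It increases with $\tau$, is supported in a ball $B(o,CR)$, and is at most $CR^2$. We have $\nu\ge\min(\tau,1)$ everywhere, and $\nu=1$ wherever $U[\tau]>0$.

In $\R^d$, the function $u[\sigma]$ likewise increases with $\sigma$ and is supported in a ball $B(o,CR)$. The density $\nu=\sigma+\Delta u[\sigma]$ takes values in $[0,1]$. It equals $1$ on $\{u[\sigma]>0\}$, and equals $\sigma$ almost everywhere else; see \cite[section 2]{LP10} and \cite{Friedman}. Both odometers commute with translations.

The next lemma collects three standard estimates. Part (i) follows from the Harnack inequality and the difference estimates \cite[Chapter 6]{LL}. Part (ii) is the maximum principle, applied to $U[\tau]-|\cdot-x|^2$. Part (iii) combines the Caccioppoli and mean value inequalities.

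\begin{lemma}\label{standard}
Let $r\ge C$.
\begin{enumerate}
\item[(i)] If $g\ge0$ and $|\Delta g|\le\lambda$ on $B(x,r)$, then $g\le C(g(x)+\lambda r^2)$ on $B(x,r/2)$, and $|\nabla g|(x)\le C(g(x)/r+\lambda r)$.
\item[(ii)] If $\tau=0$ on $B(x,r)$ and $U[\tau](x)>0$, then $U[\tau]\ge r^2$ at some point of the outer boundary of $B(x,r)$.
\item[(iii)] If $g\ge0$ is subharmonic on $B(x,r)$, then $\sum_{B(x,r/8)}|\nabla g|\le\frac Cr\sum_{B(x,r)}g$.
\end{enumerate}
Part \emph{(ii)} and the first bound of \emph{(i)} hold also in $\R^d$, for all $r>0$.
\end{lemma}

\subsection{Barriers and Killed Random Walk}

Fix $h$ with $C\le h\le R$. Let $\tau_0:\Z^d\to\{0,\dots,M\}$ be supported in $B(o,2R)$, and let $\tau\ge0$ satisfy $\tau_0-\frac14\le\tau\le\tau_0$. Put $u=U[\tau]$ and $\nu=\tau+\Delta u$. Let $V:\Z^d\to[0,h^{-2}]$ vanish on $\{u>0\}$ and equal $h^{-2}$ outside a ball $B(o,CR)$, and write
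\[ L=V-\Delta. \]
We call a function $f$ a \emph{barrier} for these data if
\begin{equation}\label{barrier}
h^2\le f\le CR^2,\qquad Vf\ge1-\nu,\qquad Lf\ge\tau_0^h-\tau.
\end{equation}
In particular $Lf\ge0$.

Let $G_V$ be the Green's function of $L$. It is symmetric, and corresponds to simple random walk killed at $y$ with probability $V(y)/(1+V(y))$. From any starting point, this walk dies within $R^2$ steps with probability at least $c$. Put $\Lambda=\log R$ if $d=2$, and $\Lambda=1$ if $d\ge3$. Fixing $x$ and writing $\phi=G_V(x,\cdot)$, we obtain
\begin{equation}\label{crude}
0<\phi(y)\le C\Lambda e^{-c|y-x|/R^2},\qquad\sum\phi\le CR^2.
\end{equation}
Since $L\phi=1_{\{x\}}$, we have $\sum\phi Lg=g(x)$ for every bounded $g$. In particular,
\begin{equation}\label{totals}
\sum\phi V=1,\qquad\sum\phi Lf=f(x).
\end{equation}

The following proposition is proved in section~\ref{s.proofs}. Its first part will bound the variance of the error in internal DLA, and its second part the error made by rotors.

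\begin{prop}\label{key}
Let $f$ be a barrier, and let $S=\{Lf\ge\frac14\}$. For every $x\in\Z^d$, the function $\phi=G_V(x,\cdot)$ satisfies
\[ \text{\emph{(i)}}\ \sum_{\{\tau_0=0\}}\phi^2\le C\Lambda\,\frac{f(x)^2}{h^2},\qquad\qquad\text{\emph{(ii)}}\ \sum_{\{\tau_0\ne1\}\cup S}|\nabla\phi|\le C\log R\,\frac{f(x)}h. \]
\end{prop}

\section{Divisible Sandpile}\label{s.sandpile}

\subsection{Comparison of Odometers}

We pass from $\R^d$ to $\Z^d$ in a way that preserves first moments. Let $\omega(z)=\prod_i(1-|z_i|)_+$, and for a density $\varsigma$ on $\R^d$ put
\[ T\varsigma(y)=\int\omega(z-y)\varsigma(z)\,dz,\qquad y\in\Z^d. \]

\begin{lemma}\label{transfer}
If $\varsigma:\R^d\to[0,M+1]$ is measurable and supported in $B(o,CR)$, then $|U[T\varsigma]-u[\varsigma]|\le C\log R$ on $\Z^d$.
\end{lemma}

\begin{proof}
Let $g$ be the Green's function of $\Z^d$, or minus the potential kernel if $d=2$, and let $G$ be its counterpart in $\R^d$. Then $g(x)=G(x)+c_d+O(|x|^{-d})$ for a constant $c_d$ \cite[Chapter 4]{LL}. The weights $\omega(z-y)$, $y\in\Z^d$, have sum $1$ and barycenter $z$. So by Taylor's theorem,
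\[ \sum_y\omega(z-y)g(x-y)=G(x-z)+c_d+O(|x-z|^{-d}),\qquad|x-z|\ge2d. \]
For $|x-z|<2d$ the error is integrable in $z$.

Write $u=u[\varsigma]$ and $\nu=\varsigma+\Delta u$. The function $\varsigma-\nu$ is bounded, has integral zero and is supported in $B(o,CR)$, and $u=G*(\varsigma-\nu)$. Hence $W=g*T(\varsigma-\nu)$ satisfies
\[ |W-u|\le C\log R,\qquad T\varsigma+\Delta W=T\nu\le1. \]
By minimality, $U[T\varsigma]\le W+C\log R$.

For the reverse bound, note that $W-U[T\varsigma]$ is subharmonic on the finite set $\{T\nu=1\}$. If $T\nu(y)<1$, then $u$ vanishes within distance $\sqrt d$ of $y$. So $u(y)\le C$ by Lemma~\ref{standard}(i), and $W(y)\le C\log R$. The maximum principle completes the proof.
\end{proof}

\subsection{Comparison of Domains}

Let $\overline\mu$ and $\underline\mu$ be the restrictions to $\Z^d$ of $\sigma^d$ and $\sigma_d$. By monotonicity, it suffices to prove the outer bounds of Theorem~\ref{main} for $\overline\mu$, and the inner bounds for $\underline\mu$.

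For the rotor-router model, we associate to each lattice configuration $\mu$ the function
\begin{equation}\label{slack}
s(y)=\min\Big\{\frac14,\ \frac{C_1}{\dist(y,\{\mu\ne1\})}\Big\}1_{\{\mu(y)=1\}},
\end{equation}
where $C_1$ is chosen in Lemma~\ref{noise}. We take $\kappa=C_1+d$ in (\ref{theta}), and write $\overline s,\underline s$ for the functions associated to $\overline\mu,\underline\mu$. For the other two models we set $s=0$ and $\theta=0$. The next lemma serves for all three.

\begin{lemma}\label{domains}
Let $K\ge3$ and $h\ge C\sqrt{\log R}$, and suppose that $\eps=(K+2)h\le R$. Let $x\in\Z^d$.
\begin{enumerate}
\item[(i)] If $x\in D((\sigma-\theta)_\eps)$, then either $\underline\mu(x)\ge1$ or $U[(\underline\mu-\underline s)_h](x)>2h^2$.
\item[(ii)] If $x\notin D((\sigma+\theta)^\eps)$, then $\overline\mu=0$ and $U[(\overline\mu+\overline s)^h]\le h^2$ on $B(x,Kh)$.
\end{enumerate}
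\end{lemma}

\begin{proof}
If $\overline\mu(y)=1$, there is a point $z\in B(y,d)$ with $\sigma(z)=1$, and
\[ \dist(y,\{\overline\mu\ne1\})\ge\dist(z,\{\sigma\ne1\})-2d. \]
By the choice of $\kappa$ it follows that $\overline s(y)\le\theta(z)$. The same applies to $\underline\mu$. Thus $\overline\mu+\overline s\le(\sigma+\theta)^d$ and $\underline\mu-\underline s\ge(\sigma-\theta)_d$. With $h'=h+2d$, this gives
\begin{equation}\label{Tbounds}
(\overline\mu+\overline s)^h\le T\big((\sigma+\theta)^{h'}\big),\qquad(\underline\mu-\underline s)_h\ge T\big((\sigma-\theta)_{h'}\big).
\end{equation}

(i) Suppose that $\underline\mu(x)=0$. Then $\sigma$ vanishes at a point of $B(x,d)$, so $(\sigma-\theta)_\eps=0$ on $B(x,2h)$. Hence $u[(\sigma-\theta)_\eps](x)>0$. By Lemma~\ref{standard}(ii) there is a vector $y$ with $|y|=2h$ and $u[(\sigma-\theta)_\eps](x+y)\ge4h^2$. Since $(\sigma-\theta)_\eps(\cdot+y)\le(\sigma-\theta)_{h'}$, we get $u[(\sigma-\theta)_{h'}](x)\ge4h^2$. Now apply (\ref{Tbounds}) and Lemma~\ref{transfer}.

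(ii) For $|y|<Kh$ we have $(\sigma+\theta)^{h'}(\cdot+y)\le(\sigma+\theta)^\eps$. So both $(\sigma+\theta)^{h'}$ and its odometer vanish on $B(x,Kh)$. Again apply (\ref{Tbounds}) and Lemma~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Take $K=3$. The inner bound follows from Lemma~\ref{domains}(i), since $U[\underline\mu]\ge U[\underline\mu_h]$. If $x\notin D(\sigma^\eps)$, then $\overline\mu=0$ and $U[\overline\mu]\le h^2$ on $B(x,3h)$. By Lemma~\ref{standard}(ii) with $r=2h$, the odometer $U[\overline\mu]$ vanishes at every neighbor of $x$. So $x$ receives no mass.
\end{proof}

\section{Internal DLA and the Rotor-Router Model}\label{s.particles}

We treat the two models together. Fix $\mu:\Z^d\to\{0,\dots,M\}$ supported in $B(o,2R)$. One particle stays at each site where $\mu\ge1$. The others move one at a time, each until it settles at an empty site. After $t$ steps in all, let $\eta_t(y)$ be the number of particles at $y$, and let $w_t(y)$ be the number of steps that have been taken from $y$. Let $A_t=\{\eta_t\ge1\}$, so that $w_t=0$ off $A_t$. We drop the subscript for the final state.

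Every component of $A$ meets the support of $\mu$, so $A$ and its boundary lie in a ball $B_*=B(o,CR^d)$. Recall that $s$ is given by (\ref{slack}) for rotors, and is zero for internal DLA.

\begin{theorem}\label{odometers}
Let $h\le R$. Suppose that $h\ge C\log R$ for the rotor-router model, or that $h^\alpha\ge C\log R$ for internal DLA. Then the following statements hold always in the first case, and with probability at least $1-e^{-ch^\alpha}$ in the second.
\begin{enumerate}
\item[(i)] Every site $x$ with $U[(\mu-s)_h](x)>2h^2$ belongs to $A$.
\item[(ii)] $w\le2U[(\mu+s)^h]+h^2$ on $\{\mu=0\}$.
\end{enumerate}
\end{theorem}

\subsection{The Error Term}

For a function $\phi$ on $\Z^d$, put
\begin{equation}\label{Mdef}
\Mart_t(\phi)=\sum\phi\,(\eta_t-\mu-\Delta w_t)=\sum\phi\,(\eta_t-\mu)-\sum w_t\Delta\phi.
\end{equation}
A step from $y$ to $y'$ changes this quantity by $\phi(y')-\phi(y)-\Delta\phi(y)$. For internal DLA it is therefore a martingale. For rotors, the changes cancel over each full turn, so
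\begin{equation}\label{rotorerror}
|\Mart_t(\phi)|\le C\sum_{y\,:\,2d\,\nmid\,w_t(y)}|\nabla\phi|(y).
\end{equation}

Given a barrier $f$, define $N_t(x)=\Mart_t(G_V(x,\cdot))$. Then $N_t$ is bounded and $LN_t=\eta_t-\mu-\Delta w_t$, so
\begin{equation}\label{corrected}
L(w_t-N_t)=\mu-\eta_t+Vw_t.
\end{equation}
The next lemma says that $N_t$ is small compared with the barrier.

\begin{lemma}\label{noise}
Let $h$ be as in Theorem~\ref{odometers}. Let $f$ be a barrier for which $\tau_0\le\mu$ and $Lf\ge\max(\mu-\tau_0,s)$. Then
\begin{equation}\label{small}
|N_t(x)|\le\tfrac1{10}\big(f(x)+w_t(x)\big)\qquad\text{for all $t$ and all $x\in B_*$ with $\mu(x)=0$.}
\end{equation}
This holds always for rotors, and with probability at least $1-e^{-ch^\alpha}$ for internal DLA.
\end{lemma}

\begin{proof}
Fix such an $x$, and write $\phi=G_V(x,\cdot)$.

\emph{Rotors.} Let $\rho(y)=\dist(y,\{\mu\ne1\})$. A site $y$ outside $\{\tau_0\ne1\}\cup S$ has $\mu(y)=1$ and $\rho(y)>4C_1$. The ball $B(y,\rho(y)/2)$ does not contain $x$, so $\phi$ is subharmonic there. Moreover $s\ge cC_1/\rho(y)$ on this ball. Cover all such sites by a Whitney family of balls $B(y,\rho(y)/16)$, so that the balls $B(y,\rho(y)/2)$ have bounded overlap. By Lemma~\ref{standard}(iii) and (\ref{totals}), the sum of $|\nabla\phi|$ over these sites is at most
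\[ \frac C{C_1}\sum\phi s\le\frac C{C_1}f(x). \]
Together with Proposition~\ref{key}(ii) and (\ref{rotorerror}), this gives
\[ |N_t(x)|\le C\Big(\frac1{C_1}+\frac{\log R}h\Big)f(x). \]
We now fix $C_1$ large, and take $h/\log R$ large.

\emph{Internal DLA.} Let $m=C\Lambda$ be an upper bound for $\phi$. For $|\lambda|\le1/(2m)$, put $\psi=1+\lambda\phi$ and
\[ Y_t=\prod_y\psi(y)^{\eta_t(y)-\mu(y)}\Big(\frac{\psi(y)}{\psi(y)+\Delta\psi(y)}\Big)^{w_t(y)}. \]
A step from $y$ to $y'$ multiplies $Y_t$ by $\psi(y')/(\psi(y)+\Delta\psi(y))$. So $Y_t$ is a positive martingale with $Y_0=1$.

We bound the two factors from below. Since $\phi\Delta\phi\ge-m1_{\{x\}}$,
\[ \log\frac\psi{\psi+\Delta\psi}\ge-\frac{\lambda\Delta\phi}\psi=-\lambda\Delta\phi+\frac{\lambda^2\phi\Delta\phi}\psi\ge-\lambda\Delta\phi-2\lambda^2m1_{\{x\}}. \]
Also $0\le\lambda\phi-\log\psi\le\lambda^2\phi^2$. Apart from the one moving particle, $\eta_t-\mu\le1_{\{\mu=0\}}$. Writing $Q=\sum_{\{\mu=0\}}\phi^2$, we obtain
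\[ \log Y_t\ge\lambda N_t(x)-\lambda^2\big(Q+m^2+2mw_t(x)\big). \]

Let $\gamma>0$ be a small constant, and take $\lambda=\pm\gamma h^2/(mf(x))$. By the maximal inequality, with probability at least $1-2e^{-\gamma^2h^2/m}$ we have $\log Y_t\le\gamma^2h^2/m$ for all $t$ and for both signs. Since $\{\mu=0\}\subset\{\tau_0=0\}$, Proposition~\ref{key}(i) gives $|\lambda|Q\le C\gamma f(x)$. Using $m\le h^2\le f(x)$, we conclude that
\[ |N_t(x)|\le\gamma f(x)+|\lambda|\big(Q+m^2+2mw_t(x)\big)\le C\gamma\big(f(x)+w_t(x)\big). \]
Fix $\gamma$ so that $C\gamma\le\frac1{10}$. Finally, $h^2/m\ge ch^\alpha$ and $h^\alpha\ge C\log R$, so we can sum the error probabilities over $x\in B_*$.
\end{proof}

\subsection{Inner Estimate}

\begin{proof}[Proof of Theorem~\ref{odometers}(i)]
Take $\tau_0=\mu_h$ and $\tau=(\mu-s)_h$. With $u=U[\tau]$ and $\nu=\tau+\Delta u$, set
\[ V=\frac{1-\nu}{h^2},\qquad f=h^2+G_V(\mu-\tau). \]
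Then $Lf=1-\nu+\mu-\tau$. Since $\tau_0^h\le\mu$, the function $f$ is a barrier to which Lemma~\ref{noise} applies. Assume (\ref{small}).

Since $Vu=0$, we have $Lu=\tau-\nu$. By (\ref{corrected}) at the final time,
\[ L(w-N)\ge\mu-1=L(u+f-2h^2). \]
Applying $G_V$ gives $w-N\ge u+f-2h^2$. If $x\in B_*$ is not in $A$, then $\mu(x)=w(x)=0$, and so
\[ u(x)\le2h^2-f(x)+|N(x)|\le2h^2. \]
Outside $B_*$ we have $u=0$.
\end{proof}

\subsection{Outer Estimate}

Here we choose the killing rate so that the barrier is a difference of two odometers.

\begin{proof}[Proof of Theorem~\ref{odometers}(ii)]
Take $\tau_0=\tau=\mu$, with $u=U[\mu]$ and $\nu=\mu+\Delta u$. Let $v=U[(\mu+s)^h]$, and let $\nu'$ be the corresponding final density. Set
\[ f=v-u+h^2,\qquad V=\frac{1-\nu}f. \]
Then $Lf=1-\nu'+(\mu+s)^h-\mu$. So $f$ is a barrier to which Lemma~\ref{noise} applies. Assume (\ref{small}).

We show by induction on $t$ that $w_t\le f$ on $\{V>0\}$. Suppose that this holds at time $t$, so that $Vw_t\le1-\nu$. By (\ref{corrected}),
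\[ L(w_t-u-N_t)=\nu-\eta_t+Vw_t\le0\qquad\text{on }A_t. \]
On the outer boundary of $A_t$ we have $w_t=\mu=0$, so $w_t-u-N_t\le f/10$ there. Since $Lf\ge0$, the maximum principle extends this inequality to $A_t$. Using (\ref{small}) again, we get
\begin{equation}\label{bootstrap}
w_t\le\tfrac{10}9u+\tfrac29f\qquad\text{on }\{\mu=0\}.
\end{equation}
On $\{V>0\}$ we have $\mu=u=0$. Hence $w_{t+1}\le\frac29f+1\le f$ there, which completes the induction. At the final time, (\ref{bootstrap}) gives $w\le2v+h^2$ on $\{\mu=0\}$.
\end{proof}

\subsection{Comparison of Domains}

It remains to show that the cluster cannot cross a ball in which the odometer is small. For a single source, results of this kind are the ``thin tentacle'' lemmas of \cite[Lemma A]{JLS1} and \cite[Proposition 4.2]{LP17}. We give a proof for arbitrary sources. It uses the following crossing estimate, of a type found in \cite{AG2,DLYY}.

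\begin{lemma}\label{crossing}
Let $Y\subset\Z^d$ have at most $n$ points, where $n\ge1$, and let $m\ge Cn^{1/d}$. The probability that simple random walk reaches distance $m/4$ from its starting point, with all earlier positions in $Y$, is at most $\exp\big(-c(m^d/n)^{1/(d-1)}\big)$.
\end{lemma}

\begin{proof}
We may assume that $n\ge m/4$. Let $\varrho=K_1(n/m)^{1/(d-1)}$, with $K_1$ a large constant. Call a site $z$ \emph{crowded} if $\#(Y\cap B(z,\varrho))>c_1\varrho^d$. Suppose that $z$ is not crowded. The walk from $z$ leaves $B(z,\varrho)$ by time $\lfloor\varrho^2/4\rfloor$ with probability at most $\frac14$. If $c_1$ is small, it lies in $Y\cap B(z,\varrho)$ at that time with probability at most $\frac14$. So with probability at least $\frac12$ it leaves $Y$ before it leaves $B(z,\varrho)$.

Consider the shells of thickness $1$ and radii $4j\varrho$ about the starting point, for $1\le j\le m/(32\varrho)$. There are at least $m/(64\varrho)$ of them. Balls of radius $\varrho$ centered in different shells are disjoint. So the number of shells containing a crowded site is at most $n/(c_1\varrho^d)$, which is at most $m/(128\varrho)$ for large $K_1$. By the strong Markov property, each of the other shells contributes a factor $\frac12$.
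\end{proof}

\begin{lemma}\label{tentacle}
There is a constant $\beta>0$ with the following property. If $r\ge C$ and $\mu=0$ on $B(x,r)$, then the event
\[ \{x\in A,\ \ w\le\beta r^2\text{ on }B(x,r)\} \]
is impossible for rotors, and has probability at most $e^{-cr^\alpha}$ for internal DLA.
\end{lemma}

\begin{proof}
Write $\mathcal N(r')=\#(A\cap B(x,r'))$, and let $b$ be a small constant to be chosen below.

\emph{Step 1.} Let $\chi$ be a cutoff which is $1$ on $B(x,r/2)$ and $0$ off $B(x,r-2)$, with $|\nabla\chi|\le C/r$ and $|\Delta\chi|\le C/r^2$. On the event in question, (\ref{Mdef}) gives
\[ \mathcal N(r/2)\le C\beta r^d+\Mart(\chi). \]
For rotors, $|\Mart(\chi)|\le Cr^{d-1}$. For internal DLA, on this event $\Mart(\chi)$ is made of at most $Cr^{d+2}$ increments, each of size at most $C/r$. By Azuma's inequality, applied to the steps taken from $B(x,r)$, the probability that the event occurs and $\Mart(\chi)>br^d/2$ is at most $e^{-cr^d}$. Taking $\beta$ small in terms of $b$, we may therefore assume that $\mathcal N(r/2)\le br^d$.

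\emph{Step 2.} Let $n\ge1$ and $K_0n^{1/d}\le m<r'\le r/2$, with $K_0$ a large constant. We claim that the event
\begin{equation}\label{halving}
\mathcal N(r')\le n,\qquad\mathcal N(r'-m)>n/2
\end{equation}
is impossible for rotors, and has probability at most $\exp\big(-cn(m^d/n)^{1/(d-1)}\big)$ for internal DLA.

For rotors, (\ref{rotorerror}) applied to indicators of single sites gives $|\Delta w|\le C$ on $B(x,r)$. If $\mathcal N(r')\le n$, then every site of $B(x,r'-m/2)$ is within distance $Cn^{1/d}$ of an empty site. So $w\le Cn^{2/d}$ on this ball, by Lemma~\ref{standard}(i). Now use a cutoff between the radii $r'-m$ and $r'-m/2-2$ in (\ref{Mdef}) and (\ref{rotorerror}). We get
\[ \mathcal N(r'-m)\le Cn\Big(\frac{n^{2/d}}{m^2}+\frac1m\Big)\le\frac n2. \]

For internal DLA, begin a \emph{trial} whenever the moving particle visits the shell of thickness $1$ and radius $r'-m/2$ about $x$, provided that no trial is under way and at most $n$ sites of $B(x,r')$ are occupied. The trial succeeds if the particle reaches distance $m/4$ from the place where the trial began, and fails if the particle settles first. Given the past, a trial succeeds with probability at most the bound $p$ of Lemma~\ref{crossing}.

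Each failure fills a site of $B(x,r')$. On the event (\ref{halving}), each particle settling in $B(x,r'-m)$ accounts for at least one success. So there are at least $n/2$ successes among the first $3n$ trials. This has probability at most $2^{3n}p^{n/2}$, which is at most $p^{n/4}$ if $K_0$ is large. The claim follows.

\emph{Step 3.} Put $n_k=2^{-k}br^d$. For those $k\ge0$ with $n_k\ge r/8$, put
\[ m_k=K_0n_k^{1/d}+c_0r\cdot\begin{cases}1/\log r,&d=2,\\(r/n_k)^{(d-2)/d},&d\ge3.\end{cases} \]
Choose $b$ and $c_0$ so small that $\sum m_k\le r/4$. Let $r_0=r/2$ and $r_{k+1}=r_k-m_k$. If $x\in A$, then $A$ joins $x$ to the complement of $B(x,r)$, so $\mathcal N(r/4)\ge r/4$. Since $\mathcal N(r_0)\le n_0$, the event (\ref{halving}) must occur with $(n,m,r')=(n_k,m_k,r_k)$ for one of these $O(\log r)$ values of $k$. The exponent $n_k(m_k^d/n_k)^{1/(d-1)}$ is at least $cr^2$ if $d\ge3$, and at least $cr^2/\log^2r$ if $d=2$. Summing over $k$ completes the proof.
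\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Fix $K\ge3$ with $\beta K^2\ge3$, and define $h$ by $\eps=(K+2)h$, where $\eps$ is measured in lattice units. The inner bounds follow from Lemma~\ref{domains}(i) and Theorem~\ref{odometers}(i), applied to $\underline\mu$.

For the outer bounds, start from $\overline\mu$ and let $x\notin D((\sigma+\theta)^\eps)$. By Lemma~\ref{domains}(ii) and Theorem~\ref{odometers}(ii), we have $\overline\mu=0$ and $w\le3h^2\le\beta(Kh)^2$ on $B(x,Kh)$. Apply Lemma~\ref{tentacle} with $r=Kh$, and for internal DLA sum over $x\in B_*$.
\end{proof}

\section{Point Sources and Regular Boundary Points}\label{s.regular}

In this section we return to the lattice $\delta\Z^d$, and constants may depend on the sources.

\subsection{Multiple Point Sources}

We use the following known results for one source. They are \cite[Theorem 1.3]{LP09} for the divisible sandpile, \cite[Theorem 4.1]{LP17} for rotors, and the main theorems of \cite{JLS1,JLS2,AG2} for internal DLA.

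\begin{theorem}\label{single}
Start $\lfloor\Leb(B(o,r))\rfloor$ particles at the origin of $\Z^d$, with $r$ large. The cluster contains $B(o,r-m)\cap\Z^d$ and is contained in $B(o,r+m)$. Here $m=C$ for the divisible sandpile, and $m=C\log r$ for the rotor-router model with any initial rotors. For internal DLA, $m=C(\log r)^{1/\alpha}$, and the conclusion holds with probability tending to one; if $d=2$, the probability is at least $1-1/r$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{points}]
Let $B_i'(t)$ be the ball of volume $t\lambda_i/2$ centered at $x_i$, and put $\varsigma(t)=2\sum_i1_{B_i'(t)}$. Then $D(\varsigma(t))=Q(t)$, by \cite[Lemmas 2.14 and 6.1]{LP10}.

Split the particles at each source into two groups whose sizes differ by at most one. By the abelian property, we may first let each of the $2k$ groups aggregate as though the others were absent. By Theorem~\ref{single}, the resulting configuration lies between the restrictions to the lattice of $\varsigma(1-C\eps_\delta)$ and $\varsigma(1+C\eps_\delta)$. These densities omit the value $1$, so $\theta=0$ for them. After a fixed dilation of space, Theorem~\ref{main} applies to both, with constants independent of $\delta$. Since
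\[ \varsigma(t-C\eps)\le\varsigma(t)_\eps\le\varsigma(t)^\eps\le\varsigma(t+C\eps) \]
for $t$ near $1$ and small $\eps$, the result follows.
\end{proof}

\subsection{Regular Boundary Points}

The following comparison lemma is a variant of Caffarelli's argument for directional monotonicity \cite{Caf98}. It holds both in $\R^d$, for continuous functions, and in $\delta\Z^d$, with the Laplacian normalized so that $\Delta|x|^2=1$.

\begin{lemma}\label{local}
Let $0<\lambda\le1$ and $r>\delta$. Suppose that on $B(y,2r)$ we have $u_1,u_2\ge0$ and
\[ \Delta u_1\le1+\tfrac\lambda8,\qquad\Delta u_2\ge1-\tfrac\lambda8\ \text{ where }u_2>0,\qquad u_1\ge(1+\lambda)u_2-\tfrac12\lambda r^2. \]
Then $u_1(y)\ge u_2(y)$.
\end{lemma}

\begin{proof}
The function $u_1-(1+\lambda)u_2+\frac\lambda2|\cdot-y|^2$ is superharmonic on $B(y,r)\cap\{u_2>0\}$. It is nonnegative where $u_2=0$, and on the boundary of $B(y,r)$. So it is nonnegative at $y$.
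\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
Let $\eps=C\eps_\delta$, and put $\sigma^+=(\sigma+\theta)^\eps$ and $\sigma^-=(\sigma-\theta)_\eps$, with $\theta=0$ except for rotors. Both $\mathcal A$ and $D^\Points$ lie between $D(\sigma^-)^\Points$ and $D(\sigma^+)$. The set of points where $\sigma=1$ and $\dist(\cdot,\{\sigma\ne1\})<r$ has measure $O(r)$. So $\theta$ contributes $O(\eps+\delta\log(1/\delta))$ to the integrals of $\sigma^\pm$, and in all three models
\begin{equation}\label{L1}
\int(\sigma^+-\sigma^-)\le C\eps.
\end{equation}

(i) Define $\sigma^{++}$ and $\sigma^{--}$ in the same way with $2\eps$ in place of $\eps$. By translation and monotonicity, the cube of side $\delta$ about any point of $D(\sigma^+)\setminus D(\sigma^-)$ lies in $D(\sigma^{++})\setminus D(\sigma^{--})$. Conservation of mass gives $\Leb(D(\sigma^{++}))\le\int\sigma^{++}$ and $\Leb(D(\sigma^{--}))\ge\int\sigma^{--}$. Now use (\ref{L1}) for $2\eps$.

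(ii) Write $u=u[\sigma]$ and $u^\pm=u[\sigma^\pm]$. On $\{u^+>0\}$ we have $\Delta(u^+-u^-)\ge\sigma^--\sigma^+$. So $u^+-u^-$ is at most the Green potential of $\sigma^+-\sigma^-$ in a fixed large ball. A regular point $x_0$ is at positive distance from the sources, so (\ref{L1}) gives
\begin{equation}\label{supnorm}
u-C\eps\le u^-\le u^+\le u+C\eps\qquad\text{near }x_0.
\end{equation}

By the regularity theory for the obstacle problem \cite{Caf98,KN}, near $x_0$ the boundary $\partial D$ is a smooth hypersurface and $u$ is smooth on $\overline D$. On $\partial D$ its gradient vanishes and its Hessian is $2d\,n\otimes n$, where $n$ is the unit normal. Let $e$ be the inner normal at $x_0$. Then $\partial_eu\ge cu$ near $x_0$, and hence
\begin{equation}\label{monotone}
u(\cdot+te)\ge(1+ct)u\qquad\text{near $x_0$, for small }t>0.
\end{equation}
Fix a small $r$, and take $t=C_2\eps$ and $\lambda=ct$, with $C_2$ large. By (\ref{supnorm}) and (\ref{monotone}), Lemma~\ref{local} applies near $x_0$ to the pairs $(u(\cdot+te),u^+)$ and $(u^-,u(\cdot-te))$. Thus
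\[ u(\cdot-te)\le u^-\le u^+\le u(\cdot+te) \]
near $x_0$, which gives the two inclusions.

For the divisible sandpile, let $U$ be the odometer on $\delta\Z^d$, multiplied by $\delta^2$. By Lemma~\ref{transfer}, and (\ref{supnorm}) with $\eps=2d\delta$, we have $|U-u|\le C\delta$ near $x_0$. A second difference of $u$ is an average of second derivatives. The Hessian of $u$ vanishes off $\overline D$, and near $x_0$ it is Lipschitz on $\overline D$ and nonnegative definite on $\partial D$. So the lattice Laplacian of $u$ is at most $1+C\delta$ near $x_0$, and it is at least $1-C\delta$ at distance greater than $\delta$ from $D^c$. The same holds for translates of $u$.

Now take $t=C_2\delta$ and $\lambda=ct$, and apply Lemma~\ref{local} on the lattice to the pairs $(u(\cdot+te),U)$ and $(U,(u(\cdot-te)-C\delta^2)_+)$. We get
\[ u(\cdot-te)-C\delta^2\le U\le u(\cdot+te) \]
near $x_0$. Since $u$ is comparable there to $\dist(\cdot,D^c)^2$, the result follows.
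\end{proof}

\begin{remark}
Theorem~\ref{main} implies \cite[Theorem 1.2]{LP10}. Suppose that $\sigma$ is continuous almost everywhere and that $\{\sigma\ge1\}=\overline\Omega$ with $\Omega$ open. Then $\sigma^\pm\to\sigma$ in $L^1$ as $\eps,\delta\to0$, so $u^\pm\to u$ uniformly \cite[Lemma 2.16]{LP10}. Hence $D(\sigma^-)$ eventually contains any given compact subset of $\{u>0\}\cup\Omega$. By Lemma~\ref{standard}(ii), $D(\sigma^+)$ eventually lies in any given outer neighborhood of this set. For fixed $\eps$, the error probabilities in Theorem~\ref{main}(ii) are summable along any sequence with $\delta_n^\alpha\log n\to0$.
\end{remark}

\section{Lower Bounds}\label{s.lower}

We work again in $\Z^d$, and until the last paragraph of this section $d=2$. Let $\mu$ be either of the two configurations in Theorem~\ref{lower}, with divisible sandpile odometer $u$ and final density $\nu$. We keep the notation $A,\eta_t,w,\Mart$ of section~\ref{s.particles}.

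By Theorems~\ref{main} and~\ref{single}, $\nu=1$ on $B(o,R-C\sqrt{\log R})$ and $\nu=0$ off $B(o,R+C\sqrt{\log R})$. Moreover, for internal DLA,
\begin{equation}\label{good}
\PP\big(\err_R(A)>\log^2R\big)\le1/R.
\end{equation}
For $0.9R\le|z|\le R$ we have $u(z)=|z|^2-R^2-2R^2\log(|z|/R)+O(R)$. For the point source this is contained in \cite[section 2]{LP17}, and for the disk it follows from Lemma~\ref{transfer} and the radial solution in $\R^2$. Expanding the logarithm gives
\begin{equation}\label{profile}
u(z)=2(R-|z|)^2+O\big(R+(R-|z|)^3/R\big).
\end{equation}

\subsection{Dipoles}

We use the discrete dipoles of \cite{JLS1}, but place the pole well outside the cluster. Let $n$ be a unit vector, and let $R^{0.7}\le r\le R^{0.9}$. Put $\xi=(R+r)n$, and let $\zeta$ be a lattice point nearest $\xi$. With $g$ as in the proof of Lemma~\ref{transfer}, set
\[ K_{n,r}(z)=\frac\pi2\sum_{i=1}^2n_i\big(g(z-\zeta)-g(z-\zeta-e_i)\big). \]
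On $B(o,R+3r/4)$ this function is discrete harmonic and satisfies
\begin{equation}\label{dipole}
K_{n,r}(z)=\frac{n\cdot(\xi-z)}{|\xi-z|^2}+O(|\xi-z|^{-2}).
\end{equation}

\begin{lemma}\label{detect}
If $\err_R(A)\le\log^2R$, then $\big|\sum K_{n,r}(1_A-\mu)\big|\le C\big(\err_R(A)+\sqrt{\log R}\big)$.
\end{lemma}

\begin{proof}
By harmonicity, $\sum K_{n,r}(\nu-\mu)=0$. The function $1_A-\nu$ is supported in the annulus $||z|-R|\le m$, where $m=\err_R(A)+C\sqrt{\log R}$. On this annulus $|\xi-z|\ge r/2$ and $|n\cdot(\xi-z)|\le Cr+C|\xi-z|^2/R$. Hence
\[ |K_{n,r}(z)|\le\frac{Cr}{|\xi-z|^2}+\frac CR. \]
The annulus has at most $Cmt$ sites within distance $t$ of $\xi$. So the sum of $|K_{n,r}|$ over it is at most $Cm$.
\end{proof}

\subsection{Internal DLA}

We find polynomially many harmonic functions whose sums over the cluster are almost uncorrelated and have variance of order $\log R$. We then apply the second moment method to the associated product martingales.

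\begin{proof}[Proof of Theorem~\ref{lower}(i)]
Let $r_1=R^{0.8}$ and $r_2=R^{0.9}$, and put $H_n=K_{n,r_1}-K_{n,r_2}$. By (\ref{dipole}), on $B(o,R+r_1/2)$ we have
\begin{equation}\label{Hbound}
|H_n(z)|\le C\min\Big\{\frac1{r_1+|z-Rn|},\ \frac{r_2}{|z-Rn|^2}\Big\}.
\end{equation}
Also $H_n(z)\ge c/|z-Rn|$ when $Cr_1\le|z-Rn|\le r_2/C$ and $z$ lies in a fixed cone about the inner normal at $Rn$. Therefore
\[ c\log R\le\sum\nu H_n^2\le C\log R. \]
Choose a set of $J=\lfloor R^{0.05}\rfloor$ unit vectors such that the points $Rn$ are at distance at least $R^{0.95}$ from one another. For distinct $n,n'$ in this set, (\ref{Hbound}) gives
\[ \sum\nu|H_nH_{n'}|\le Cr_2R^{-1.9}\sum\nu(|H_n|+|H_{n'}|)\le CR^{-0.1}\log R. \]

Let $t_*$ be the time at which the process ends or a particle first leaves $B(o,R+r_1/4)$. Fix a small constant $\lambda>0$. For $H$ of the form $H_n$ or $H_n+H_{n'}$, define
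\[ Y(H)=\prod_z\big(1+\lambda H(z)\big)^{\eta_{t_*}(z)-\mu(z)}. \]
Since $H$ is harmonic, this is the final value of a bounded martingale, and $\EE Y(H)=1$.

Let $\mathcal G$ be the event that $\err_R(A)\le\log^2R$. On $\mathcal G$ we have $\eta_{t_*}=1_A$. By (\ref{Hbound}), the sums $\sum1_A|H|^3$, $\sum\mu H^2$ and $\sum|1_A-\nu|H^2$ then tend to zero uniformly. So on $\mathcal G$,
\begin{equation}\label{logY}
\log Y(H)=\lambda\sum H(1_A-\mu)-\frac{\lambda^2}2\sum\nu H^2+o(1).
\end{equation}
It follows that $Y(H_n)Y(H_{n'})=(1+o(1))Y(H_n+H_{n'})$ on $\mathcal G$ for $n\ne n'$. Hence
\[ \EE\big[Y(H_n)Y(H_{n'});\mathcal G\big]\le1+o(1). \]

For the diagonal terms, use the bound $1\le(1+a)^2/(1+2a)\le e^{2a^2}$ for $|a|\le\frac14$. Since $\eta_{t_*}-\mu\le2$, it gives $Y(H_n)^2\le R^{C\lambda^2}Y(2H_n)$ everywhere. So $\EE Y(H_n)^2\le R^{C\lambda^2}$. Fix $\lambda$ so that $C\lambda^2\le0.01$. By Cauchy--Schwarz and (\ref{good}), $\EE[Y(H_n);\mathcal G]=1-o(1)$.

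Thus $J^{-1}\sum_nY(H_n)1_{\mathcal G}$ has mean $1-o(1)$ and second moment at most $1+o(1)$. With probability tending to one, $\mathcal G$ holds and some $Y(H_n)$ exceeds $\frac12$. For this $n$, (\ref{logY}) gives $\sum H_n(1_A-\mu)\ge c\log R$. Now apply Lemma~\ref{detect} to the two dipoles making up $H_n$.
\end{proof}

\subsection{Rotor-Router Model}

We choose the initial rotors so that every incomplete turn changes the sum of a dipole in the same direction. We then show that incomplete turns are common.

\begin{proof}[Proof of Theorem~\ref{lower}(ii)]
Let $n=(1,1)/\sqrt2$ and $K=K_{n,r}$, with $r=R^{0.7}$. Let $e^{(1)},\dots,e^{(4)}$ be the directions north, east, south and west. For $z\in B(o,R+r/2)$, put
\[ \Phi_z(j)=\sum_{i=1}^j\big(K(z+e^{(i)})-K(z)\big). \]
As $K$ is harmonic, $\Phi_z(4)=\Phi_z(0)=0$, and we regard $\Phi_z$ as a function on $\Z/4\Z$. Start the rotor at $z$ in a direction $e^{(j_z)}$ for which $\Phi_z(j_z)$ is minimal. We may assume that $\err_R(A)\le\log R$. Adding the changes in $K$ over all steps gives
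\begin{equation}\label{turns}
\sum K(1_A-\mu)=\sum_z\big(\Phi_z(j_z+w(z))-\Phi_z(j_z)\big),
\end{equation}
and every term on the right is nonnegative.

For each power of two $m\in[R^{0.7},R^{0.8}]$, let $B_m=B((R-m)n,c_2m)$, where $c_2$ is a small constant. The doubled balls $2B_m$ are disjoint, lie in $A$, and contain no sources. Near these balls, the error term in (\ref{dipole}) has lattice Laplacian $O(m^{-5})$. By Lemma~\ref{standard}(i), its gradient is $O(m^{-3})$. The main term has gradient $n/|\xi-z|^2$ on the line through $o$ and $\xi$. So for $z\in2B_m$, the values $\Phi_z(1),\Phi_z(2),\Phi_z(3)$ are all at least $c/m^2$, and $j_z=0$. Let $F$ be the set of sites where $w$ is not divisible by $4$. By (\ref{turns}) and Lemma~\ref{detect}, it suffices to prove that
\begin{equation}\label{defects}
\#(F\cap2B_m)\ge cm^2\qquad\text{for each }m.
\end{equation}

First, $|w-u|\le CR$. Indeed, let $N(x)=\Mart(g(x-\cdot))$. Then $|N|\le CR$ by (\ref{rotorerror}), and $\mu+\Delta(w-N)=1_A$. By minimality, $u\le w-N+CR$. In the other direction, $w-N-u$ is subharmonic on $A$ and is at most $CR$ off $A$.

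Let $P(z)=2(R-n\cdot z)^2$, so that $\Delta P=1$. By (\ref{profile}), $w-P=o(m^2)$ on $2B_m$. Write $w-P=v_0+v_1$ on $B_m$ and its boundary, where $v_0$ is harmonic in $B_m$ and $v_1$ vanishes outside $B_m$. The second differences of $v_0$ are $o(1)$ on $\frac12B_m$. By (\ref{Mdef}) and (\ref{rotorerror}),
\[ c\sum|\nabla v_1|^2\le-\sum v_1\Delta v_1=\Mart(v_1)\le C\sum_F|\nabla v_1|. \]
So $\sum|\nabla v_1|^2\le C\,\#(F\cap2B_m)$, by Cauchy--Schwarz.

Now consider a unit square in $\frac12B_m$ with no corner in $F$. The mixed second difference of $w$ on this square is a multiple of $4$, while that of $P$ equals $2$. So that of $v_1$ is at least $1$ in absolute value. The number of such squares is therefore at most $C\sum|\nabla v_1|^2$, and the number of other squares in $\frac12B_m$ is at most $4\,\#(F\cap2B_m)$. This proves (\ref{defects}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(iii)]
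Let $m=\lfloor c_3\sqrt{\log R}\rfloor$. Let $\sigma=2$ on $\lfloor R^{1/2}\rfloor$ balls of radius $Cm^{1/d}$, centered at lattice points at distance at least $R^{1/3}$ apart, and let $\sigma=0$ elsewhere. Take $\mu$ to be the restriction of $\sigma$. Each ball has between $m$ and $Cm$ moving particles, so the balls produce disjoint and independent clusters.

With probability at least $(2d)^{-Cm^2}$, the first $m$ particles of a given ball each walk directly to its center and then along the first coordinate direction until they settle. The cluster then reaches distance $m$ from the center. For small $c_3$ this probability is at least $R^{-1/4}$, so with probability tending to one the event occurs for some ball. But if $\eps\le m/4$ in lattice units, then $D(\sigma^\eps)$ is a union of balls with the same centers and with radius $2^{1/d}(Cm^{1/d}+\eps)<m$.
\end{proof}

\section{Potential Theory Proofs}\label{s.proofs}

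In this section we prove Proposition~\ref{key}. Fix a barrier $f$ and a site $x$, and write
\[ \phi=G_V(x,\cdot),\qquad a=f(x)/h. \]
Note that $a\ge h$. If $\psi$ is $\phi$ or $f$, then $L\psi\ge0$ and $V\le1$, so
\begin{equation}\label{neighbors}
\psi(y')\le4d\,\psi(y)\qquad\text{whenever }y'\sim y.
\end{equation}

\subsection{Gradient and Energy Bounds}

The first lemma says that a barrier controls the gradient of the odometer.

\begin{lemma}\label{gradient}
We have $|\nabla u|\le Cf/h$. Consequently, for every function $g$,
\begin{equation}\label{divergence}
\Big|\sum g\Delta u\Big|\le\frac Ch\sum f|\nabla g|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in\Z^d$ with $|z|<h$, and let $q=u(\cdot+z)-u$. By Lemma~\ref{standard}(i), there is a constant $C_0$ such that $q\le C_0h^2$ on $\{u=0\}$. At a site $y$ where $q(y)>C_0h^2$, both $u(y)$ and $u(y+z)$ are therefore positive. Then $V(y)=0$, and by (\ref{barrier}),
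\[ \Delta q(y)=\tau(y)-\tau(y+z)\ge-Lf(y)=\Delta f(y). \]
So $q-f$ is subharmonic on the finite set $\{q-f>C_0h^2\}$. By the maximum principle this set is empty.

Thus $u\le u(y)+Cf(y)$ on $B(y,h)$, for every $y$. Applying Lemma~\ref{standard}(i) to $u(y)+Cf(y)-u$ gives the gradient bound. Since $u$ has finite support, (\ref{divergence}) follows by summation by parts.
\end{proof}

Next we bound the energy of each of $\phi$ and $f$ below a given level, using the other as a weight.

\begin{lemma}\label{energy}
For every $t>0$,
\[ \sum_{\{\phi\le t\}}f|\nabla\phi|^2\le Ctf(x),\qquad\sum_{\{f\le t\}}\phi|\nabla f|^2\le Ctf(x). \]
\end{lemma}

\begin{proof}
Let $\Psi(p)=pt/(p+t)$. This function is increasing and concave, with $p\Psi'(p)\le\Psi(p)\le p$, and $\Psi''\le-c/t$ on $[0,4dt]$. If $\psi$ is $\phi$ or $f$, then Taylor's theorem and (\ref{neighbors}) give
\[ L\Psi(\psi)\ge\Psi'(\psi)L\psi+\frac ct|\nabla\psi|^21_{\{\psi\le t\}}\ge\frac ct|\nabla\psi|^21_{\{\psi\le t\}}. \]
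It remains to note that
\[ \sum fL\Psi(\phi)=\sum\Psi(\phi)Lf\le\sum\phi Lf=f(x),\qquad\sum\phi L\Psi(f)=\Psi(f(x))\le f(x).\qedhere \]
\end{proof}

We also need cutoffs adapted to the sources. For $k=0,1$, let
\[ \zeta_k(y)=\min\big\{1,\ 2\dist(y,\{\tau_0>k\})/h\big\}. \]
The set $S=\{Lf\ge\frac14\}$ contains $\{\tau_0^h>\tau_0\}$. So $\zeta_k=0$ on $\{\tau_0>k\}$, and $\zeta_k=1$ on $\{\tau_0\le k\}\setminus S$. Moreover $|\nabla\zeta_k|\le2/h$, and $\nabla\zeta_k$ is supported on $S$ and its neighbors. By (\ref{totals}) and (\ref{neighbors}),
\begin{equation}\label{cutoff}
\sum_S\phi\le4ha,\qquad\sum\phi|\nabla\zeta_k|\le Ca.
\end{equation}

\subsection{Level Sets of the Green's Function}

To prove the first part of Proposition~\ref{key}, we count the sites of $\{\tau_0=0\}$ at which $\phi$ exceeds a given level. Where $f$ is small we use (\ref{divergence}), and where $f$ is large we use the Sobolev inequality.

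\begin{lemma}\label{levels}
Let $E(t)=\#\{y:\tau_0(y)=0,\ \phi(y)>t\}$. For every $t>0$,
\[ E(t)\le\frac18E(t/2)+C\,\frac{ha}t+C\Big(\frac at\Big)^{d/(d-1)}. \]
\end{lemma}

\begin{proof}
Write $b=a/t$, $E=E(t/2)$ and $r=h+E^{1/d}$. Let $\chi$ be the function of $\phi$ which is $0$ for $\phi\le t/2$, is $1$ for $\phi\ge t$, and is linear in between. Let $\psi$ be the function of $f$ which is $1$ for $f\le hr$, is $0$ for $f\ge2hr$, and is linear in between. Put
\[ g_1=\zeta_0\chi\psi,\qquad g_2=\zeta_0\chi(1-\psi). \]
By (\ref{cutoff}),
\begin{equation}\label{count}
E(t)\le\sum g_1+\sum g_2+4hb.
\end{equation}

Let $W$ consist of the sites counted by $E$, together with their neighbors. Then $\#W\le CE$, and $\phi\ge t/(8d)$ on $W$. Both $|\nabla g_1|$ and $|\nabla g_2|$ vanish off $W$, and are at most $|\nabla\zeta_0|+|\nabla\chi|+|\nabla\psi|$. By (\ref{neighbors}), $\nabla\chi$ is supported in $\{\phi\le4dt\}$, and $\nabla\psi$ in $\{f\le8dhr\}$. So (\ref{cutoff}) and Lemma~\ref{energy} give
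\[ \sum_W|\nabla\zeta_0|\le Cb,\qquad\sum_W\frac fh|\nabla\chi|^2\le Cb,\qquad\sum_W|\nabla\psi|^2\le\frac{Cb}r. \]
We have $f/h\le Cr$ on the support of $\nabla g_1$, and $f/h\ge cr$ on the support of $\nabla g_2$. By Cauchy--Schwarz,
\begin{equation}\label{both}
\sum\frac fh|\nabla g_1|+r\sum|\nabla g_2|\le C\big(rb+\sqrt{rbE}\big).
\end{equation}

On the support of $g_1$ we have $\tau=0$, so $1=\Delta u+(1-\nu)$ there. Also $g_1\le2\phi/t$, and $f\le2hr$ on this support. By (\ref{barrier}) and (\ref{totals}),
\[ \sum g_1(1-\nu)\le\sum g_1Vf\le\frac{4hr}t\le4rb. \]
Hence (\ref{divergence}) gives
\[ \sum g_1\le4rb+C\sum\frac fh|\nabla g_1|. \]
The support of $g_2$ has at most $E\le r^d$ points. H\"older's inequality and the Sobolev inequality on $\Z^d$ give
\[ \sum g_2\le r\,\|g_2\|_{d/(d-1)}\le Cr\sum|\nabla g_2|. \]
Combining these bounds with (\ref{count}) and (\ref{both}), we obtain $E(t)\le C(rb+\sqrt{rbE})$. Since $rb=hb+E^{1/d}b$, the lemma follows from Young's inequality.
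\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}(i)]
Let $t$ run over the numbers $2^jt_0\le\max\phi$, where $j\ge0$ and $t_0=R^{-2}$. Multiply Lemma~\ref{levels} by $t^2$ and sum. The terms $\frac18t^2E(t/2)=\frac12(t/2)^2E(t/2)$ can be absorbed on the left, except for the first. That one is at most $t_0\sum\phi\le C$, by (\ref{crude}). Therefore
\[ \sum_tt^2E(t)\le C+Cha\Lambda+Ca^{d/(d-1)}\sum_tt^{(d-2)/(d-1)}. \]
The last sum is $O(\log R)$ if $d=2$ and $O(1)$ if $d\ge3$. Since $a\ge h$, the right side is at most $C\Lambda a^2$. Finally,
\[ \sum_{\{\tau_0=0\}}\phi^2\le t_0\sum\phi+4\sum_tt^2E(t).\qedhere \]
\end{proof}

\subsection{Gradient of the Green's Function}

\begin{proof}[Proof of Proposition~\ref{key}(ii)]
Let $F=\{\tau_0\ne1\}\cup S$, and set
\[ H=\sum_F\frac{h\phi}f,\qquad J=\sum\Big(\frac{f|\nabla\phi|^2}{h\phi}+\frac{\phi|\nabla f|^2}{hf}\Big). \]
By Cauchy--Schwarz, $\sum_F|\nabla\phi|\le\sqrt{HJ}$. So it suffices to bound both $H$ and $J$ by $Ca\log R$.

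By Lemma~\ref{energy}, each dyadic level of $\phi$ contributes at most $Ca$ to the first part of $J$, and each dyadic level of $f$ contributes at most $Ca$ to the second. There are $O(\log R)$ levels of $f$, and $O(\log R)$ levels of $\phi$ above $t_1=R^{-4d-6}$. By (\ref{neighbors}) and (\ref{crude}), the sites with $\phi\le t_1$ contribute at most $CR^2\sqrt{t_1}\sum\sqrt\phi\le C$ to the first part. Thus $J\le Ca\log R$.

To bound $H$, let $\zeta$ be either $\zeta_0$ or $1-\zeta_1$, and put $g=\zeta h\phi/f$. In both cases $\zeta$ is supported in $F$. By (\ref{neighbors}),
\[ \frac fh|\nabla g|\le C\Big(\phi|\nabla\zeta|+|\nabla\phi|+\frac{\phi|\nabla f|}f\Big). \]
The left side vanishes except on $F$ and its neighbors, and the sum of $h\phi/f$ over these sites is at most $CH$. So (\ref{divergence}), (\ref{cutoff}) and Cauchy--Schwarz give
\[ \Big|\sum g\Delta u\Big|\le Ca+C\sqrt{HJ}. \]

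We now split $F$ into three parts. The set $S$ contributes at most $h^{-1}\sum_S\phi\le4a$ to $H$. For the set $\{\tau_0=0\}\setminus S$, take $\zeta=\zeta_0$. On its support $1=\Delta u+(1-\nu)$, and $\sum g(1-\nu)\le h\sum\phi V=h\le a$. So this set contributes at most $Ca+C\sqrt{HJ}$. For the set $\{\tau_0\ge2\}$, take $\zeta=1-\zeta_1$. On this set $\zeta=1$ and $-\Delta u=\tau-\nu\ge\frac34$. The rest of the support of $\zeta$ lies in $S$, where $-\Delta u\ge-1$. So this set also contributes at most $Ca+C\sqrt{HJ}$.

Altogether $H\le Ca+C\sqrt{HJ}$. Since $H$ is finite, it follows that $H\le C(a+J)\le Ca\log R$.
\end{proof}

\section{Open Problems}

For the divisible sandpile we have obtained an error of order $\delta$ only near regular points. Does Theorem~\ref{main}(i) hold with $\eps=C\delta$? The factor $\sqrt{\log(1/\delta)}$ comes entirely from Lemma~\ref{transfer}. For the rotor-router model, one can ask for which densities the correction $\theta$ may be dropped.

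Theorem~\ref{lower}(i) bounds from below the larger of the inner and outer errors. It is conjectured in \cite{AG3} that each of them is of order $\log R$ infinitely often, and our argument does not separate the two. Finally, the rotors in Theorem~\ref{lower}(ii) are chosen to make the error large. Whether the fluctuations are bounded when all rotors start in the same direction remains open.

\end{document}
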